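# Schaeffer's theorem for isentropic gas dynamics: generic small solutions are piecewise smooth for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For generic small Schwartz initial data, the entropy solution of the one-dimensional isentropic Euler equations has finitely many shocks in every strip $0\le t\le T$. It is $C^\infty$ outside these shocks and finitely many characteristics. The same holds for every genuinely nonlinear $2\times2$ system in which merging shocks emit a rarefaction at leading order.

## 1. Introduction

### Known results

Schaeffer [20] proved that, for a convex scalar conservation law, Schwartz data outside a meagre set produce solutions that are smooth off a locally finite family of shock curves. Dafermos and Geng [11] treated a special $2\times2$ system whose shock and rarefaction curves coincide, so that shocks reflect no waves. Caravenna and Spinolo [7] showed that Schaeffer's theorem fails for a genuinely nonlinear $3\times3$ system. They asked, crediting Bressan, whether it holds for suitable classes of $2\times2$ systems.

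For gas dynamics, the results I know are of three kinds.

* **Up to the first singularity.** Chen, Hu and Shen [8], using the method of Bressan and Chen [4], show that generic data of any size produce finitely many $C^{1/3}$ cusps at the first blow-up time. They name the development of shocks as the next step.
* **Shortly after it.** A shock issuing from a nondegenerate cusp was constructed, locally in time, by Lebaud [18], Chen and Dong [9] and Kong [16]. See [6, 10, 12, 21] for larger systems.
* **For all time.** Small BV solutions are continuous off countably many curves and points [13, 3], and are SBV at all but countably many times [2]. This allows shocks to be dense.

### The theorem

Consider a smooth, strictly hyperbolic, genuinely nonlinear system
$$U_t+F(U)_x=0,\qquad U\in\mathbb R^2,$$
near a constant state. Choose Riemann invariants $w=(r,s)$ vanishing at that state, with
$$r_t+\lambda r_x=0,\qquad s_t+\mu s_x=0,\qquad \lambda<\mu,\quad \lambda_r>0,\quad \mu_s>0.$$
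Write $-$ and $+$ for left and right states. Small shocks of strength $\sigma>0$ satisfy
$$\begin{aligned}\text{1-shock:}&\quad \sigma=r^--r^+,& s^--s^+&=\sigma^3G(r^-,r^+,s^-),\\ \text{2-shock:}&\quad \sigma=s^--s^+,& r^--r^+&=\sigma^3\hat G(s^-,s^+,r^+),\end{aligned}\tag{1}$$
with $G,\hat G$ smooth. We assume
$$G(0)>0,\qquad \hat G(0)>0.\tag{H}$$
This is the strict form of the classical condition that two merging shocks of one family emit a rarefaction of the other [14].

Condition (H) holds for $v_t-u_x=0$, $u_t+p(v)_x=0$ whenever $p'<0<p''$. Indeed, put $c=\sqrt{-p'}$ and $r,s=u\pm\int c\,dv$. Across a shock in which $v$ jumps by $\ell$ in absolute value, the other invariant drops by
$$\Big(\ell\int c^2\,dv\Big)^{1/2}-\int c\,dv=\frac{c'^2}{24c}\,\ell^3+O(\ell^4).$$
So (H) covers isentropic Euler for every $\gamma\ge1$, in Lagrangian or Eulerian coordinates.

**Theorem.** Assume (H). There is $\varepsilon>0$ such that the following holds on the open set
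$$\mathcal U=\Big\{w_0\in\mathcal S(\mathbb R)^2:\ \int|w_0'|\,dx+\sup_x|x\,w_0'(x)|<\varepsilon\Big\}.$$

**(A)** Let $w_0$ lie outside a meagre subset of $\mathcal U$. Then for every $T$ the entropy solution has finitely many shock curves in $[0,T]\times\mathbb R$, and it is $C^\infty$ outside these curves and finitely many characteristics. Each shock curve starts either where shocks of its own family merge, or at a birth point. After a birth at time $t_*$, its strength is comparable to $(t-t_*)^{1/2}$, $t-t_*$ or $(t-t_*)^2$.

**(B)** For every $T$ there is an open dense set of $w_0\in\mathcal U$ whose solution is locally Lipschitz in $(0,T)\times\mathbb R$ outside finitely many Lipschitz curves.

The set $\mathcal U$ is a dilation-invariant neighbourhood of $0$ in Schaeffer's space. It puts no bound on the number of shocks. The theorem therefore answers the question of [7] for small data under (H). I do not prove it for large data, or when only the total variation is small.

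### Outline

Shocks emit waves of the other family. These waves carry weak singularities, and can focus into new shocks that emit in turn. The proof controls this process in four steps.

1. Weak singularities stay in one explicit class through all births, mergers and reflections (§§3–5).
2. By (H), shocks of the two families stay in disjoint cones, and characteristics from centred fans never focus (§5).
3. The finite structure can break down only through one of three degeneracies along a single characteristic (§6).
4. These degeneracies are meagre (§7). The solution map is not known to be differentiable where shocks accumulate, so we replace Thom transversality by a two-point estimate derived from $L^1$ stability.

## 2. Conventions and quoted results

Normalize $\lambda(0)=-1$, $\mu(0)=1$ and $\lambda_r(0)=\mu_s(0)=1$. The reflection $x\mapsto-x$, $(r,s)\mapsto(-s,-r)$ preserves our hypotheses and exchanges the families. So each statement below has a mirror version. Hats denote mirror quantities.

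We use two results on solutions of small total variation.

**(S1)** [3, 1]. Entropy solutions exist globally, with $\mathrm{TV}\,U(t)\le C\,\mathrm{TV}\,U(0)$, and
$$\int_{x_1}^{x_2}|U-\tilde U|(t)\,dx\le C\int_{x_1-2t}^{x_2+2t}|U-\tilde U|(0)\,dx .$$

**(S2)** [5]. A weak solution that is $L^1$-continuous in time, has uniformly small total variation, and has only admissible shocks, is the entropy solution.

By finite propagation speed, the limits of the data at infinity play no role in (S1) and (S2).

We also use two facts from [15, Theorems 21.6 and 8.41]. Analytic sets have the Baire property. By the Kuratowski–Ulam theorem, a set with the Baire property in a product of two Polish spaces is meagre if all its sections in one direction are meagre.

All states satisfy $|w|\le C\varepsilon$. We take $\varepsilon$ so small that all speeds are within $10^{-2}$ of $\pm1$, and the functions $m,a$ below are within $10^{-3}$ of $1$.

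## 3. Calculus along characteristics

Let $w$ be a locally Lipschitz solution. Define $m(r,s)$ by $(\lambda-\mu)m_s=\lambda_sm$ and $m(r,0)=1$. Put
$$D=\partial_t+\lambda\partial_x,\quad X=m\partial_x,\quad y=Xr,\quad a=\lambda_r/m,\quad \omega=(dx-\lambda\,dt)/m .$$
Then $d\Phi=X\Phi\,\omega+D\Phi\,dt$ for any function $\Phi$. The mirror of $y$ is denoted by $q=\hat m s_x$.

Label the 1-characteristics by $\xi$ and set $J=x_\xi/m$. Then $r=r(\xi)$ and, as in Lax [17],
$$r'=yJ,\qquad DJ=ar',\qquad Dy=-ay^2.\tag{2}$$

For smooth $f(r,s)$ define
$$f^\flat=\int_0^s\frac{mf_s}{\lambda-\mu}\,ds,\qquad f^\sharp=f_r-af^\flat .$$
Since $Ds=(\lambda-\mu)s_x$, we have $\partial_\xi f=f_rr'+J\,Df^\flat=f^\sharp r'+D(Jf^\flat)$. Hence, for almost every $\xi$,
$$\frac{d}{d\xi}\int_{t^0(\xi)}^{t^1(\xi)}f\,dt=\Big[f\,\frac{dt^i}{d\xi}+f^\flat J\Big]_{i=0}^{i=1}+r'\int_{t^0}^{t^1}f^\sharp\,dt .\tag{3}$$
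No derivative of $s$ appears in (3).

### Jets

Define polynomials $P_k$ in $y_1,\dots,y_k$, with coefficients smooth in $(r,s)$, by $P_1=-ay_1^2$ and
$$P_{k+1}=y_1\partial_rP_k-ay_1(y_{k+1}+P_k^\flat)+\sum_{j\le k}\big[(y_{j+1}+P_j^\flat)\,\partial_{y_j}P_k-P_j\,\partial_{y_j}P_k^\flat\big].$$
Here $\flat$ acts on the coefficients. For example, $P_2=-3ay_1y_2-a^\sharp y_1^3$. For $k\ge2$, $P_k$ is affine in $y_k$.

A *transversal* is a Lipschitz curve uniformly transversal to the 1-characteristics. The 1-wave is *smooth* on an open set, or along a transversal, if there are locally Lipschitz functions $y_1=y,y_2,\dots$ with
$$dr=y_1\omega,\qquad dy_k=(y_{k+1}+P_k^\flat)\,\omega+P_k\,dt.\tag{4}$$
A characteristic is called smooth if the wave is smooth near it. Where both waves are smooth, (4) and its mirror show that $w$ is $C^\infty$.

Where $y\ne0$, let $R_1=1/y$, $R_2=-y_2/y^3,\dots$ be obtained from the $y_k$ by the formulas for derivatives of an inverse function. Then (4) becomes
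$$dR_k=(R_{k+1}+f_k^\flat R_1)\,dr+f_k\,dt,\qquad f_1=a,\quad f_{k+1}=f_k^\sharp.\tag{5}$$
Indeed, if $DR_k=f_k$, the chain rule gives $XR_k=yR_{k+1}+f_k^\flat$. Then (3), with label $r$, gives $DR_{k+1}=f_k^\sharp$. A characteristic focuses when $R_1$ increases to $0$, and (5) stays regular there.

### Tame singularities

Let a transversal issue from a point $Q$ to one side of the characteristic through $Q$. Put $\tau=|\int_Q\omega|$ along it. The wave is *tame* on that side if it is smooth on the transversal away from $Q$, $y$ has a finite limit at $Q$, and
$$y_2=A\tau^{-1/2}+B+o(1)\qquad(\tau\to0).\tag{6}$$
We call $(r,y,A,B)$ the *one-sided jet* at $Q$. A smooth wave has $A=0$ and $B=y_2$.

**Lemma 1 (transport).** Consider a strip of 1-characteristics joining transversals $\Gamma$ and $\Gamma'$.

(i) If $w$ is locally Lipschitz in the closed strip and the 1-wave is smooth along $\Gamma$, then it is smooth in the strip and along $\Gamma'$.

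(ii) Suppose the strip lies on one side of a characteristic $\gamma$, $w$ is locally Lipschitz in it away from $\gamma$, and the wave is tame along $\Gamma$. Put $I_1=\int_\gamma a\,dt$, $I_2=\int_\gamma a^\sharp dt$ and $J_0=1+yI_1$. If $J_0>0$, the wave is tame along $\Gamma'$, with jet
$$\Big(r,\ \frac y{J_0},\ \frac A{J_0^{5/2}},\ \frac{B-y^3I_2}{J_0^3}\mp\frac{16A^2I_1}{3J_0^4}\Big).\tag{7}$$
The upper sign refers to the right side.

*Proof.* (i) Extend the $y_k$ by solving $Dy_k=P_k$. They are locally Lipschitz, because the equations for $k\ge2$ are successively linear. The defects $e_k=\partial_\xi y_k-J(y_{k+1}+P_k^\flat)$ vanish on $\Gamma$. By the definition of $P_{k+1}$ they satisfy $De_k=\sum_{j\le k}e_j\,\partial_{y_j}P_k$, so they vanish everywhere.

(ii) Take $\xi=\int\omega$ along $\Gamma$, so that $J=1$ there. Then $r'=y\pm2A|\xi|^{1/2}+O(\xi)$. By (3), the integrals $I_1(\xi),I_2(\xi)$ along neighbouring characteristics are Lipschitz in $\xi$. Since $D(J^3y_2)=-a^\sharp r'^3$, on $\Gamma'$ we have
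$$J=J_0\pm2AI_1|\xi|^{1/2}+O(\xi),\qquad J^3y_2=A|\xi|^{-1/2}+B-y^3I_2+o(1).$$
Also $\tau=J_0|\xi|\pm\frac43AI_1|\xi|^{3/2}+O(\xi^2)$ on $\Gamma'$. Eliminating $\xi$ gives (7). ∎

## 4. Local solutions

Along a 1-shock of speed $\Lambda$, put $\alpha^\pm=(\Lambda-\lambda^\pm)/m^\pm$ and $\hat\alpha^\pm=(\Lambda-\mu^\pm)/\hat m^\pm$. Then
$$\dot r^\pm=\alpha^\pm y^\pm,\qquad \dot s^\pm=\hat\alpha^\pm q^\pm,\qquad \alpha^\pm=\pm\sigma\big(\tfrac a2+O(\sigma)\big).\tag{8}$$
Differentiating (1) gives the reflection law
$$q^+=\kappa\,q^--\sigma^3(k^-y^-+k^+y^+).\tag{9}$$
Here $k^\pm$ and $(\kappa-1)/\sigma^2$ are smooth functions of $(r^-,r^+,s^-)$, and $k^\pm=\frac34G(0)+O(\varepsilon)>0$. The first-order term of $\kappa$ vanishes because $\partial_r[(\Lambda-\mu)/\hat m]=0$ when $\Lambda$ is held fixed at the value $\lambda$.

In this section we work near a point $Q$, translated to the origin, and constants may depend on the local data. The solutions constructed have total variation $O(\varepsilon)$ for a short time, because $r$ is transported and $s_x$ is bounded below off the shock. By (S1) and (S2), they agree with the entropy solution near $Q$.

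**Lemma 2 (one shock).** Suppose the data are Lipschitz on each side of a 1-shock. Then the solution keeps this form as long as its Lipschitz constants stay bounded and $\sigma$ stays bounded below.

*Proof.* This is classical [19], and we recall the iteration. The left state is the Lipschitz solution for any Lipschitz extension of the left data. On the right, work in the frame of the shock, where $r$ is outgoing and $s$ is incoming. Given an iterate, find the shock path from $\dot x=\Lambda$. Solve the linear transport equation for $r$ from the initial data. Then solve the one for $s$, with boundary value (1) computed from the new $r$. For a time depending only on the stated bounds, this map preserves a ball of $W^{1,\infty}$ and contracts in $L^\infty$. ∎

**Lemma 3 (merger).** Suppose the data are Lipschitz on each side of $Q$, and the two limits are joined by two or more consecutive 1-shocks. For a short time the solution has one 1-shock and a 2-fan centred at $Q$. Off the shock, $y$ is bounded, and $q$ is bounded outside the fan. In the fan, $\hat R_k=\int_0^t\hat f_k\,dt$, and for $t>0$ the 2-wave is smooth up to the edges.

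*Proof.* Let $(r^+,s^*)$ be the state reached from $w^-$ by a single 1-shock. For two incoming shocks, $s^+-s^*$ is smooth in their strengths and vanishes when either strength does. By (1) it equals
$$\sigma_1\sigma_2(\sigma_1+\sigma_2)\big(3G(0)+O(\varepsilon)\big)>0 .$$
Since $s^+$ increases with $s^-$ in (1), induction gives $s^*<s^+$ for any number of shocks.

Insert to the right of $Q$ an interval of length $\nu$ on which $r=r^+$ and $s$ rises linearly from $s^*$ to $s^+$. Apply Lemma 2. By (2), (8) and (9), the following hold for a time independent of $\nu$:

* $y$ is bounded and $\sigma$ is bounded below;
* $q$ is bounded, except on characteristics from the inserted interval;
* on those characteristics, $1/q=\int_0^t\hat a\,dt+O(\nu)$, with a positive initial value.

Let $\nu\to0$, using (S1). The inserted interval becomes a centred fan, labelled by $s$, with $\hat R_1=\int_0^t\hat a\,dt$. By (3), the functions $\int_0^t\hat f_k\,dt$ satisfy the mirror of (5). ∎

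Now let the data be continuous at $Q$, with $s$ Lipschitz. Put $\rho=|r-r(Q)|$. A side of $Q$ is *nonfocal* if $r$ is Lipschitz there. It is *focal with exponent* $\beta\in\{\frac12,1,2\}$ if $r$ is decreasing there and
$$-R_1=\Theta(\rho),\qquad \Theta(0)=0,\qquad \Theta'(\rho)\sim b\beta\rho^{\beta-1},\quad b>0 .$$

**Lemma 4 (birth).** Suppose each side is focal or nonfocal, and at least one is focal. Let $\bar\beta$ be the largest exponent. For a short time the solution has exactly one shock, a 1-shock issuing from $Q$. The solution is continuous at $Q$ and locally Lipschitz on each side of the shock elsewhere, and $q$ is bounded. No 1-characteristic issues from $Q$. Along the shock, on each focal side,
$$1.02\,t\le\Theta(\rho)\asymp|R_1|,\qquad \Theta(\rho)\,\dot\rho\asymp\sigma\asymp t^{1/\bar\beta}.\tag{10}$$

*Proof.* Restrict to a neighbourhood in which $\rho\Theta'\ge\Theta/3$ and $\Theta\asymp\rho^\beta$. Delete the part $\rho<\nu$ of each focal side and close the gap. Add a constant of size $O(\nu^3)$ to $s$ on the right, so that (1) holds. Apply Lemma 2. We obtain bounds for a time independent of $\nu$.

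On a focal side, the value of $\rho$ at the shock increases. Let $\bar\rho$ be the largest such value. On a nonfocal side $y$ is bounded, so $|\dot r|\le C\sigma$. Hence $\bar\rho/2\le\sigma\le2\bar\rho$ for a short time.

On a focal side, (2) gives
$$-R_1=(1+O(\nu^3))\,\Theta(\rho)-\int_0^ta\,dt .$$
We claim that $\Theta(\rho)>1.02\,t$ at the shock. At a first time of equality we would have $0<-R_1\le0.03\,t$, and (8) would give
$$\frac d{dt}\Theta(\rho)\ge\frac{1.02\,t}{3\rho}\cdot\frac{0.2\,\rho}{0.03\,t}>2 .$$
This is impossible at a first time of equality, which proves the claim.

Since $\Theta$ is increasing, every unabsorbed characteristic of that side satisfies $|R_1|\asymp\Theta\ge\max(t,\Theta(\nu))$. In particular $\Theta(\rho)\dot\rho\asymp\sigma$ at the shock. This gives $\dot{\bar\rho}\le C\bar\rho^{1-\bar\beta}$, and so
$$ct\le\bar\rho^{\bar\beta}\le\nu^{\bar\beta}+Ct .$$
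As $\bar\beta\le2$, the products $\sigma^3|y^\pm|$ are uniformly bounded. By (9), so is $q$.

The approximate solutions therefore exist for a uniform time, with $|y|\le C/t$ and $|q|\le C$. Let $\nu\to0$. On a nonfocal side, the characteristic absorbed at time $t$ starts at distance $\asymp\int_0^t\sigma>0$ from $Q$. On a focal side it has $\rho>0$, by (10). So no 1-characteristic issues from $Q$. ∎

We use two kinds of birth.

* A *cusp*: the arriving 1-characteristic is smooth, and $R_1=R_2=0>R_3$ at $Q$. Both exponents are then $2$.
* A *corner*: the arriving wave is tame on both sides before $Q$, and $\bar\beta\le1$.

The characteristic arriving at a corner is not smooth. Otherwise $R_1\le0$ would have a smooth maximum there, forcing $R_2=0$.

For a function $h$ of $t$ on one side of $0$, write $h\in\mathcal W$ if
$$\dot h=h_1|t|^{-1/2}+h_2+o(1).$$
Call $(h(0),h_1,h_2)$ its coefficients. A smooth function of elements of $\mathcal W$ lies in $\mathcal W$, and its coefficients depend smoothly on theirs.

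**Lemma 5.** After a cusp, $r^\pm$ and $\sigma^3y^\pm$ lie in $\mathcal W$, with coefficients depending smoothly on $(w,R_3,R_4)$ at $Q$. After a corner, $r^\pm$ are Lipschitz, $\sigma^3y^\pm=O(t^2)$ and $\frac d{dt}(\sigma^3y^\pm)=O(t)$.

*Proof. Corner.* By (10), $\sigma\le Ct$ and $|y^\pm|\le C/t$. Hence $\dot r^\pm$ is bounded. By (4), $\dot y=\alpha y_2+O(y^2)$ along the shock. So it suffices to show $\sigma|y_2|\le C/t^2$.

On a focal side, $|R_2|\le C\rho^{\beta-1}$, and so $|y_2|\le C\rho^{-2\beta-1}$. Integrating (10) gives $\rho^{\beta+1}\asymp t\sigma$. Thus
$$\sigma|y_2|\le C/(t\rho^\beta)\le C/t^2 .$$
On a nonfocal side, tameness gives $|y_2|\le C(t\sigma)^{-1/2}$, which is enough.

*Cusp.* Measure $r$ from $r(Q)$. By (10), $|r^\pm|\asymp t^{1/2}$. Also $s=s(Q)+O(t)$ along the characteristics absorbed at time $t$. By (5), at the shock,
$$R_1=-br^2-b'r^3+t(a_0+a_1r)+O(t^2).$$
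Here $b=-R_3/2$, and all coefficients are smooth in $(w,R_3,R_4)$ at $Q$.

Put $z_\pm=|r^\pm|\sqrt{b/(a_0t)}$. By (10), these stay in a compact subset of $(1,\infty)$. Equation (8) becomes
$$t\dot z_\pm=-\frac{z_\pm}2+\frac{z_++z_-}{2(z_\pm^2-1)}+t^{1/2}g_\pm(z)+O(t),$$
with $g_\pm$ smooth in $z$ and in the same parameters. The maximum $N$ of $z_+$ and $z_-$ satisfies
$$t\dot N\le\frac{N(3-N^2)}{2(N^2-1)}+Ct^{1/2}.$$
So $e=(N-\sqrt3)_+$ is bounded and obeys $t\dot e\le-ce+Ct^{1/2}$. Integrating from $0$ gives $e=O(t^{1/2})$. The minimum is treated in the same way. Therefore $Z=z-(\sqrt3,\sqrt3)=O(t^{1/2})$, and
$$t\dot Z=\mathsf MZ+t^{1/2}g(\sqrt3,\sqrt3)+O(t),\qquad \mathsf M=\tfrac14\begin{pmatrix}-7&1\\1&-7\end{pmatrix}.$$
The eigenvalues of $\mathsf M$ are $-\frac32$ and $-2$. Integrating from $0$ again,
$$Z=t^{1/2}(\tfrac12-\mathsf M)^{-1}g(\sqrt3,\sqrt3)+O(t).$$

Say that $h$ has *order* $n$ if $h=t^n(c_0+c_1t^{1/2}+O(t))$, with $c_0,c_1$ smooth in the parameters. We have shown that $r^\pm$ and $\sigma$ have order $\frac12$, and that $R_1$ has order $1$ with $c_0\ne0$. By (8), $\dot r^\pm$ has order $-\frac12$. By (5), $R_2$ has order $\frac12$ and $\dot R_1$ has order $0$. Hence $\frac d{dt}(\sigma^3/R_1)$ has order $-\frac12$. ∎

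Call a map *triangular* if it is smooth and its $j$-th component depends only on the first $j$ variables, with positive derivative in the $j$-th.

**Lemma 6 (crossing).** Let $Q$ be a point of a 1-shock, a merger, a cusp or a corner. Suppose all waves arriving at $Q$ are tame before $Q$, and fix a side of the 2-characteristic through $Q$. Then the outgoing 2-wave is tame on that side. Its one-sided jet is a triangular function of the incoming one.

* If $Q$ is not a birth, this function depends smoothly on the one-sided jets of the 1-characteristics ending at $Q$.
* At a cusp, it depends smoothly on $(r,R_3,R_4)$.
* At a corner, it is the identity.

If $Q$ is an interior point of a single shock and the three arriving characteristics are smooth, then the outgoing one is smooth. The same statement then holds for $(s,q_1,q_2,q_3)$, with parameters $(r,y_1,y_2,y_3)^\pm$.

*Proof.* In the smooth case, (4) and (8) show that all incoming traces are $C^\infty$ in $t$. By (1), so is $s^+$. Solving the mirror of (4) successively defines the $q_k^+$. The coefficient of $q_k^-$ in $q_k^+$ is $\kappa(\hat\alpha^-/\hat\alpha^+)^{k-1}>0$.

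In general, on either side of a shock,
$$\dot q=\hat\alpha\,(q_2-\hat a^\flat q^2)-\hat aq^2,\qquad |d\hat\tau|=|\hat\alpha\,dt| .$$
We have $\hat\alpha=\hat\alpha_0+\hat\alpha_1|t|^{1/2}+O(t)$ with $\hat\alpha_0<0$. Here $\hat\alpha_1=0$ except at a cusp, where Lemma 5 applies. Hence the mirror of (6) is equivalent to $q\in\mathcal W$, and the two sets of coefficients determine each other successively and smoothly.

The same holds for $y^\pm$ when $Q$ is not a birth, since then $\alpha^\pm\ne0$. Now (9) and Lemma 5 give $q^+\in\mathcal W$, with the stated dependence. At a corner, $\kappa-1$ and $\sigma^3k^\pm y^\pm$ have zero coefficients, so the jet is unchanged.

On the earlier side of a merger, apply this argument to each incoming shock in turn. On the earlier side of a birth, no shock is crossed. ∎

## 5. Regular solutions

Put
$$\mathcal C_1=\{|x+t|\le t/50\},\qquad \mathcal C_2=\{|x-t|\le t/50\}.$$
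The entropy solution with data in $\mathcal U$ is *regular on* $[0,T)$ if the following hold in each strip $[0,T']\times\mathbb R$ with $T'<T$.

* There are finitely many shock curves, called *arcs*, and the $i$-arcs lie in $\mathcal C_i$. They meet only at their end points, called *nodes*. Away from nodes, $w$ is locally Lipschitz up to each side of the arcs.
* Each node is a cusp, a corner, or a merger approached with bounded $y$ and $q$. After it, the solution is as in Lemma 3 or 4.

The solution is classical for a short time, so it is regular on a maximal interval $[0,T^*)$ with $T^*>0$.

Traced backward, a characteristic never meets an arc or node of its own family. It therefore comes from $t=0$ or from the centre of a fan.

**Lemma 7 (separation).** For a regular solution, with $C$ depending only on $F$:

(i) A 1-characteristic lying in $\mathcal C_1$ at time $t$ stays in $x<0$ during $[t/2,t]$. Moreover $y\le3/t$ in $\mathcal C_1$.

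(ii) $y>0$ on characteristics from fan centres, and $y\ge-C\varepsilon/t$ outside $\mathcal C_1$.

*Proof.* Part (i) follows from the speed bounds and (2).

For (ii), it suffices to consider characteristics that do not pass through nodes. Such a characteristic lies in $\mathcal C_2$ at most during an interval $[t_1,1.1t_1]$.

From each point where it crosses a 2-arc, draw the two backward 2-characteristics down to time $t_1$. By the mirror of (i), $s$ is constant on them. They bound disjoint intervals at time $t_1$. So the strengths crossed satisfy
$$\sum\sigma\le\mathrm{TV}\,s(t_1)\le C\varepsilon .$$
By the mirrors of (9) and (i), at each crossing
$$y^{\rm out}\ge\hat\kappa\,y^{\rm in}-C\sigma^3/t,\qquad \hat\kappa=1+O(\sigma^2).$$
This inequality uses the sign in (H).

If the characteristic starts at $(0,\xi)$, then initially $y\ge-2\varepsilon/|\xi|$, and crossings occur after time $|\xi|/3$. With (2), this gives $y\ge-C\varepsilon/|\xi|$ for $t\le100|\xi|$. For $t\ge100|\xi|$ the characteristic lies in $\mathcal C_1$.

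If it starts at a fan centre, $1/y$ starts from $0$ and grows at rate $a$. While $0<1/y\le2t$, each crossing keeps it positive and multiplies it by at most $1+C\sigma$. Since $\sum\sigma\le C\varepsilon$, the inequalities $0<1/y\le2t$ persist. ∎

An *event* is a node, or a point where an arc absorbs a non-smooth characteristic of its own family. A characteristic is *special* once it has passed through an event. The two edges of a fan are special, and its interior characteristics start out non-special.

**Lemma 8.** A regular solution has finitely many events in each strip $t\le T'<T$. Non-special characteristics are smooth. Both waves are tame on both sides of every characteristic, except at focal ends and on the fan side of a fan centre.

*Proof.* This holds for small times. Suppose it holds up to time $t$.

By Lemma 7(i), the 1-characteristics lying in $\mathcal C_1$ at a time in $[t,2t]$ have met no 2-arc since time $t$. Lemma 1 gives the assertions for them. Only finitely many are special, so $\mathcal C_1$ contains finitely many events up to time $\min(2t,T')$. The same holds for $\mathcal C_2$.

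Now follow any characteristic through its finitely many crossings, applying Lemmas 1 and 6 alternately. Lemma 3 starts this argument inside new fans. ∎

## 6. The obstructions to continuation

Let the solution be regular on $[0,T)$. A *ray* is a characteristic from a point $(0,\xi)$ together with a side. At a fan centre it follows the edge on that side.

A 1-ray $\gamma$ defined on $[0,T)$ is *focal* if its one-sided value of $y$ tends to $-\infty$ as $t\to T$. Then $R_1(T)=0$. Integrating (5) defines the one-sided value $R_2(T)$, which is infinite if $A\ne0$. If $\gamma$ is not special, it also defines $R_3(T)$.

A focal ray is *bad* if one of the following holds.

**(a)** It is not special, and $R_2(T)=R_3(T)=0$.

**(b)** It is special, and $R_2(T)=0$.

**(c)** It is special or has $R_2(T)=0$. In addition, $r(T,\cdot)$ jumps at $\gamma(T)$, while for some $c>0$
$$\sup\big\{|r(t,x)-r(t,\gamma(t))|:\ |x-\gamma(t)|\le c(T-t)\big\}\to0\qquad(t\to T).$$

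**Proposition 9.** If $T^*<\infty$, there is a bad ray of one of the two families with $T=T^*$.

*Proof.* Assume there is none. Take $t_0\in(T/2,T)$ that is not the time of a node. Label the 1-characteristics near $\mathcal C_1$ by their position at time $t_0$. They meet no 2-arc afterwards, and finitely many labels are special.

We shall use the following compactness property. Suppose labels $\xi_n\to\xi_0$ from one side, and $\xi_n$ survives up to a time $t_n\to T$. Then $\xi_0$ survives on $[t_0,T)$, since the neighbours of an absorbed label are absorbed soon after it. By dominated convergence, integrals of smooth functions $f(w)$ along $\xi_n$ up to $t_n$ converge to those along $\xi_0$ up to $T$. In particular, if $R_1(\xi_n,t_n)\to0$, then $\xi_0$ is focal on that side. By Lemma 7(ii), that side is not in a fan, so it is a ray from $t=0$.

*Step 1: there are finitely many nodes before $T$.* Mergers reduce the number of arcs, so it suffices to count births. Suppose 1-births occur at $(\xi_n,t_n)$, with $t_n\to T$ and $\xi_n\to\xi_0$ strictly monotonically. For large $n$ the label $\xi_n$ is not special, so these births are cusps, and $R_1=R_2=0$ there. Hence $\xi_0$ is focal with $R_2(T)=0$. Since (b) is excluded, it is not special.

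Replace $(\xi_n,t_n)$ by the first birth with label between $\xi_0$ and $\xi_n$. The strip between these labels is then free of shocks up to time $t_n$. Let $h$ be its width in $r$.

At time $t_n$, (5) gives $R_2=O(h)$ and $R_1=O(h^2)$ across the strip. As $R_1(\xi_0,T)=0$, it follows that $T-t_n=O(h^2)$. Therefore $R_2(\xi_0,t_n)=O(h^2)$. But (5) also gives
$$|R_2(\xi_0,t_n)|=h\,|R_3(\xi_0,T)|+O(h^2).$$
So $R_3(\xi_0,T)=0$, which is case (a).

We may now assume that there are no nodes in $[t_0,T)$. By (8) and Lemma 7(i), $\dot\sigma\ge-C\sigma/t$. So each arc reaches time $T$ with strength bounded below.

*Step 2: no focal ray ends at the end point of an arc.* Suppose a focal 1-ray $\gamma$ ends at such a point $Q$. The arcs ending at $Q$ divide a backward neighbourhood of $Q$ into sectors.

By the compactness property, some label in each sector reaches $Q$. If two did, $J(\cdot,T)$ and hence $R_1(\cdot,T)$ would vanish between them, and (5) would give case (a). So exactly one does, and $r$ has a limit at $Q$ in each sector. These limits decrease strictly from left to right. Thus $r(T,\cdot)$ jumps at $Q$.

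By the mirror of Lemma 7(ii), $q$ is bounded below along $\gamma$ near time $T$. So $s$ has a limit along $\gamma$. The 2-characteristics carry this limit to the wedge between $\gamma$ and any arc bounding its sector. By (8), such an arc stays at distance at least $c(T-t)$ from $\gamma$. This proves the last condition in (c).

Since (c) is excluded, $\gamma$ is not special and $R_2(T)\ne0$. By (5), on one side of its label $\xi_0$, the surviving nearby labels satisfy
$$R_1(\xi_0,t)+c|\xi-\xi_0|\le R_1(\xi,t)<0$$
for $t$ near $T$. These labels cannot survive to time $T$, so an arc bounding the sector absorbs them. When it absorbs $\xi$, its distance from $\gamma$ is at most
$$C|\xi-\xi_0|\,|R_1(\xi_0,t)|=o(T-t).$$
This is a contradiction.

*Step 3: continuation.* Near each focal label, all labels now survive to time $T$, and $R_1(\cdot,T)\le0$ on each focal side.

* If the label is not special, then $R_2(T)=0$. Excluding (a) gives $R_3(T)<0$, so it ends at a cusp.
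* If it is special, then on each focal side either $A\ne0$ or, excluding (b), $R_2(T)$ is finite and nonzero. By (5), the exponent is $\frac12$ or $1$, so it ends at a corner.

Focal labels are therefore isolated. By the compactness property, there are finitely many.

Away from their end points, $y$ is bounded below up to time $T$, by compactness and Lemma 7(ii). With Lemma 7(i), $y^\pm$ are bounded along the 1-arcs. Likewise $q^\pm$ are bounded along the 2-arcs. Then (2) and (9) bound $y$ and $q$ above on $[t_0,T)$.

So $w(T,\cdot)$ is locally Lipschitz except at finitely many points, and Lemma 2, 3 or 4 applies at each of them. The new $i$-arcs start in $\mathcal C_i$, by Lemma 7(ii), and stay there by the speed bounds. The solution is thus regular beyond $T^*$, a contradiction. ∎

## 7. Bad rays are exceptional

Let $w,\tilde w$ be two solutions with data in $\mathcal U$. Put $L=\|w_0-\tilde w_0\|_{L^1}$, and write $\Delta$ for the difference of corresponding quantities.

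The next lemma turns $L^1$ stability into stability along characteristics. Its constant does not depend on how many shocks are nearby.

**Lemma 10.** Let $\gamma,\tilde\gamma$ be 1-characteristics of $w,\tilde w$ on $[t_0,t_1]$. Suppose that for $t_0<t<t_1$ the solutions are locally Lipschitz near them, with $q,\tilde q\ge-M$ along them. Then for $t,t'\in[t_0,t_1]$ and smooth $f$,
$$|\Delta\gamma(t')|+\Big|\Delta\int_{t_0}^{t'}f(w)\,dt\Big|\le C\big(L+|\Delta r|+|\Delta\gamma(t)|\big).\tag{11}$$
The integrals are taken along the characteristics, and $C$ depends only on $F$, $f$, $M$ and $t_1-t_0$.

*Proof.* By subdivision and continuity, we may assume that $t_1-t_0\le\varepsilon/M$ and that the solutions are Lipschitz near the closed arcs. Let $\bar s=C\varepsilon$ be an upper bound for $s$ and $\tilde s$.

Define $V=w$ to the left of $\gamma$. To the right, let $V$ be the simple wave with $r\equiv r(\gamma)$, with $s=\bar s$ at time $t_0$, and with the trace of $s$ on $\gamma$ as boundary value. It consists of a centred rarefaction and of straight characteristics leaving $\gamma$. Because $q\ge-M$, these do not cross before $t_1$, and $V$ has total variation $O(\varepsilon)$.

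Since $V$ is continuous across $\gamma$, it is an entropy solution by (S2). Define $\tilde V$ in the same way. Put $b=\max(\gamma,\tilde\gamma)(t_0)+2(t_1-t_0)$. Then (S1) gives
$$\|V(t')-\tilde V(t')\|_{L^1(-\infty,b)}\le C(L+|\Delta r|)+C_0\varepsilon|\Delta\gamma(t_0)|,$$
where $C_0$ depends only on $F$.

Solve $(\lambda-\mu)\varphi_s+\lambda_s\varphi=f_s$ with $\varphi(r,\bar s)=0$. Then $\varphi=O(\varepsilon)$, and $\varphi_t+(\lambda\varphi-f)_x=0$ in the simple wave. Hence
$$\int_{t_0}^{t'}f(w)\,dt=(t'-t_0)f(r,\bar s)-\int_{\gamma(t')}^b\varphi(V(t',x))\,dx .$$
Subtracting the same identity for $\tilde V$ gives
$$\Big|\Delta\int_{t_0}^{t'}f\,dt\Big|\le C(L+|\Delta r|)+C_f\,\varepsilon\big(|\Delta\gamma(t_0)|+|\Delta\gamma(t')|\big),$$
where $C_f$ depends only on $F$ and $f$. For $f=\lambda$, the left side is $|\Delta\gamma(t')-\Delta\gamma(t_0)|$. For small $\varepsilon$ this bounds each of $|\Delta\gamma(t_0)|$ and $|\Delta\gamma(t')|$ in terms of the other, and (11) follows. ∎

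### Certificates

We split the bad 1-rays into countably many classes on which all constants are uniform. Let $\gamma$ be a bad ray from $(0,\xi)$. Let $Q_1,\dots,Q_N$ be the points where it meets 2-arcs or 2-nodes. There are finitely many, since $\gamma$ leaves $\mathcal C_2$ before time $T/2$.

A *certificate* is a finite list of integers and rational numbers recording the following.

1. The type (a), (b) or (c), the side, and the kind of each $Q_j$. The kind specifies the number of incoming arcs, which 2-characteristics ending there are smooth, and which of their sides are focal.

2. An open interval $K_0\ni\xi$, times separating the $Q_j$, and a later time $t^\sharp<T$ at which $y<0$. If $N\ge1$, then $\xi>0$. In that case we require $|K_0|<\xi/100$, record a time $t_0\in(0.24\xi,0.26\xi)$, and label 2-characteristics by their position $\eta$ at time $t_0$.

3. A box around each $Q_j$ that meets only the arcs through $Q_j$. Also an interval around the label of each 2-characteristic ending at $Q_j$, containing no other non-smooth label. These are chosen so small that the following hold.
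   * If $Q_j$ is not a birth, then up to its time $s$ is nearly constant in each sector of the box: it differs from a recorded constant by less than a tenth of the least strength. Up to that time, the labels of each interval can be absorbed only inside the box, by the arcs bounding their sector.
   * If $Q_j$ is a birth, the labels of the interval survive until the birth time and until they meet $\gamma$. The meeting times cover a recorded interval around the birth time. At a cusp, $\partial_\eta\hat R_2\ne0$ on the label interval at the birth time.

4. An integer $M$ bounding $T$, $\|w_0\|_{C^4}$, and the locally bounded quantities used below. These are:
   * the finitely many jets involved, and their Lipschitz constants on smooth label intervals;
   * $-q$ along $\gamma$ away from births, which is bounded near time $T$ by Lemma 7;
   * the reciprocals of the strengths, of $J$ and $\hat J$ away from focal ends, and of the nonzero quantities in items 2 and 3.

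5. For type (c), a number $\delta>0$ with two properties. First, $|r(T,x)-r(\gamma)|\ge3\delta$ on a one-sided $\delta$-neighbourhood of $\gamma(T)$. Second, $|r-r(\gamma)|\le\delta$ whenever $|x-\gamma(t)|\le\delta(T-t)$ and $0<T-t\le\delta$.

6. The values of all these points, times, labels and jets, up to an error that is small compared with the preceding items.

Every bad ray has a certificate, and there are countably many certificates.

To a bad ray we attach a point $\pi\in\mathbb R^3$. If the ray is special, let $r_e,y_e$ be its values of $r,y$ on arrival at its first event.

| Type | $\pi$ |
|---|---|
| (a) | $(\xi,\ r_0(\xi),\ r_0'(\xi))$ |
| (b) | $(r_e,\ y_e,\ r_0'''(\xi))$ |
| (c), not special | $(\xi,\ r_0(\xi),\ r_0'''(\xi))$ |
| (c), special | $(r_e,\ r_0''(\xi),\ r_0'''(\xi))$ |

**Proposition 11.** Let $w_0=(r_0,s_0)$ and $\tilde w_0=(r_0+\phi,s_0)$ have bad rays with the same certificate, and suppose $\operatorname{supp}\phi\subset K_0$. Then, with $C$ depending only on $F$ and the certificate,
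$$\sum_{j=0}^3|\phi^{(j)}(\xi)|\le C\big(\|\phi\|_{L^1}+|\Delta\pi|\big).\tag{12}$$

*Proof.* Here $L=\|\phi\|_{L^1}$. Steps 1–3 are needed only if $N\ge1$.

*Step 1: the 2-characteristics.* The 2-characteristics that meet $\gamma$ near $\mathcal C_2$ have labels in $(0.2\xi,0.3\xi)$. By (S1), the two solutions coincide near this interval at time $t_0$. So they have the same profile $S(\eta)=s(t_0,\eta)$ there, the same non-smooth labels and the same jets.

By Lemma 7(ii), the mirror of Lemma 10 applies. As long as a label $\eta$ survives in both solutions,
$$|\Delta x(\eta,t)|+\Big|\Delta\int_{t_0}^tf\,dt\Big|\le CL.\tag{13}$$

Bounds on such integrals control jets. For the $R_k$ and for one-sided jets, this follows from (5) and (7). For the $y_k$, write each $P_k$ as a sum of terms $f(w)\times$monomial, integrate by parts, and apply Gronwall's inequality to $Dy_k=P_k$. These arguments work in both time directions, and for each $k$ they involve only jets of order at most $k$.

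*Step 2: the points $Q=Q_j$.* Say $t_Q\le\tilde t_Q$. We claim that
$$|\Delta Q|\le C\big(L+|\Delta\gamma(t_Q)|\big),\qquad\text{and}\quad |\Delta Q|\le CL\ \text{ if $Q$ is an event}.\tag{14}$$
We also claim that the parameters in the mirror of Lemma 6 differ by at most $C(L+|\Delta Q|)$.

Suppose first that $Q$ is not a birth. Between corresponding arcs in the box, $|s-\tilde s|\ge1/C$. By (S1), these arcs are within $CL$ of each other up to time $t_Q$.

The point $Q$ is a transversal intersection of $\gamma$ with an arc, which gives the first bound in (14). If $Q$ is an event, it is also a transversal intersection of two arcs, or of an arc with a non-smooth 2-characteristic. The latter has the same label in both solutions. With (13), this gives the second bound.

Let $\eta,\tilde\eta$ be corresponding labels ending at $Q,\tilde Q$. Let $t'$ be the smaller of $t_Q$ and the time at which $\eta$ is absorbed in $\tilde w$. If $t'<t_Q$, then at time $t'$ the characteristic $\eta$ of $w$ is within $CL$ of an arc. Transversality gives $t_Q-t'\le CL$.

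So at time $t'$, the characteristics $\eta$ and $\tilde\eta$ of $\tilde w$ are within $C(L+|\Delta Q|)$ of each other. Since $\hat J\ge1/M$, we get $|\Delta\eta|\le C(L+|\Delta Q|)$. Smooth jets at time $t_0$ are Lipschitz in $\eta$, and non-smooth labels coincide. The mirror of Lemma 10 now gives the claim about parameters.

At a corner the two labels coincide. The birth time is determined by $\hat R_1(t_0)+\int\hat a\,dt=0$ on a focal side. So (13) gives $|\Delta Q|\le CL$.

At a cusp, let $\eta,\tilde\eta$ be the two labels. By (13), in the solution $\tilde w$ both $\hat R_1(\eta,t_Q)$ and $\hat R_2(\eta,t_Q)$ are $O(L)$. Since $\eta$ survives in $\tilde w$ until $\tilde t_Q$, we get $\tilde t_Q-t_Q\le CL$. Then, in $\tilde w$,
$$\hat R_2(\eta,\tilde t_Q)=O(L),\qquad \hat R_2(\tilde\eta,\tilde t_Q)=0 .$$
As $|\partial_\eta\hat R_2|\ge1/M$, it follows that $|\Delta\eta|\le CL$. Hence $Q$, $s$, $\hat R_3$ and $\hat R_4$ all differ by $O(L)$. This proves both claims.

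*Step 3: estimate (11) holds across a birth on $\gamma$.* Here $q$ is unbounded below, so a separate argument is needed. On the recorded time interval, $r$ is constant along each ray. Let $d$ be the supremum of $|\Delta\gamma|$ on that interval.

Let $\theta(\eta)$ and $\tilde\theta(\eta)$ be the times at which the label $\eta$ meets $\gamma$ and $\tilde\gamma$. Both functions are monotone. The two families have relative speed about $2$, so (13) gives $|\theta-\tilde\theta|\le CL+d$ for the labels concerned. Since both solutions carry the same profile $S$,
$$\int|s(t,\gamma(t))-\tilde s(t,\tilde\gamma(t))|\,dt\le\int|\theta-\tilde\theta|\,|dS|\le CL+C_0\varepsilon d .$$
Here $C_0$ depends only on $F$. So $\Delta\gamma$ varies by at most $C(L+|\Delta r|)+d/2$ on the interval, and (11) follows.

*Step 4: propagation along the ray.* At corresponding points of the two rays, put
$$E_0=L+|\Delta(t,x)|+|\Delta r|,\qquad E_1=E_0+|\Delta y|,\qquad E_2=E_1+|\Delta A|+|\Delta B| .$$
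For non-special rays, also put $E_3=E_2+|\Delta y_3|$.

Each $E_k$ changes by at most a bounded factor, in either direction, between time $0$ and time $t^\sharp$. Between the points $Q_j$, this follows from (11), (14) and the remark on jets in Step 1. At the $Q_j$, it follows from Step 2 and the triangular maps of Lemma 6. We may therefore write $E_k$ without specifying the point.

At time $0$, $y_j$ equals $m^jr_0^{(j)}$ plus terms involving $s_0$ and lower derivatives of $r_0$. Hence
$$E_k\asymp L+|\Delta\xi|+\sum_{j\le k}|\phi^{(j)}(\xi)|.\tag{15}$$
For special rays, evaluating at the first event and using (14) gives
$$E_0\le C(L+|\Delta r_e|),\qquad E_1\le C(L+|\Delta r_e|+|\Delta y_e|).\tag{16}$$

*Step 5: the focal point.* We have
$$R_k(T)=R_k(t^\sharp)+\int_{t^\sharp}^Tf_k\,dt,$$
and Lemma 10 applies up to time $\min(T,\tilde T)$. Since $R_1(T)=0$ for both rays,
$$|\Delta T|\le CE_1,\qquad E_1\le C(E_0+|\Delta T|).$$
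If $R_2(T)=0$ for both rays, then $A=\tilde A=0$ at $t^\sharp$, and $E_2\le CE_1$. In case (a), we likewise get $E_3\le CE_1$.

In case (c), suppose $T<\tilde T$. By items 5 and 6 of the certificate, $|r-\tilde r|\ge\delta$ at time $T$ on an interval of length at least
$$\delta(\tilde T-T)-|\Delta\gamma(T)| .$$
By (S1), $|\Delta T|\le CE_0$. Hence $E_1\le CE_0$.

Together with (16), these bounds give:

* (a): $E_3\le CE_1$;
* (b): $E_2\le C(L+|\Delta r_e|+|\Delta y_e|)$;
* (c), not special: $E_2\le CE_0$;
* (c), special: $E_1\le C(L+|\Delta r_e|)$.

Finally, $\phi^{(j)}(\xi)=\tilde r_0^{(j)}(\tilde\xi)-r_0^{(j)}(\xi)+O(|\Delta\xi|)$ for $j\le3$. In each case, (15) and the definition of $\pi$ now give (12). ∎

**Proposition 12.** The data in $\mathcal U$ that have a bad ray form a meagre set.

*Proof.* By symmetry, consider 1-rays. Fix a certificate and a point $\xi_*\in K_0$. Choose a cutoff $\chi$, with $0\le\chi\le1$, supported in $K_0$ and equal to $1$ on an open interval $K\ni\xi_*$. Put
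$$\phi_\vartheta(x)=\chi(x)\sum_{j=0}^3\vartheta_j(x-\xi_*)^j,\qquad \vartheta\in\mathbb R^4 .$$
For $\xi\in K$, the left side of (12) is comparable to $|\vartheta|$, uniformly as the support of $\chi$ shrinks. Meanwhile $\|\phi_\vartheta\|_{L^1}/|\vartheta|\to0$. Choose the support so short that the $L^1$ term in (12) can be absorbed. Countably many such intervals $K$ cover $K_0$.

Let $Z$ be the set of data having a bad ray with this certificate and with $\xi\in K$. For any $(r_0,s_0)$, consider the section
$$\{\vartheta:\ (r_0+\phi_\vartheta,s_0)\in Z\}.$$
Choose one such ray for each $\vartheta$ in it. By (12), $|\Delta\vartheta|\le C|\Delta\pi|$. So the section lies in a Lipschitz image of $\mathbb R^3$. This is a $\sigma$-compact null subset of $\mathbb R^4$, and hence is meagre.

It remains to check that $Z$ has the Baire property. A regular solution with a bad ray is described by $w_0$ and by countably many real numbers and continuous functions. These are the nodes, the arcs, the ray, the constants in the definitions, and the characteristic flows and jets on a countable family of compact pieces.

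By continuity, every condition imposed on them can be tested at rational times and labels. Each is then a countable Boolean combination of inequalities between values, difference quotients and integrals of these functions and of $w$. By (S1), $w$ depends continuously on $w_0$. So the admissible descriptions form a Borel subset of a Polish space, and its projection $Z$ is analytic.

The four-dimensional space $\{(\phi_\vartheta,0)\}$ has a closed complement in $\mathcal S(\mathbb R)^2$. By the Kuratowski–Ulam theorem, $Z$ is meagre. There are countably many sets $Z$. ∎

## 8. Proof of the theorem

**(A)** By Propositions 9 and 12, $T^*=\infty$ on a residual set $\mathcal G\subset\mathcal U$. For data in $\mathcal G$, each strip contains finitely many arcs. By Lemma 8 it contains finitely many special characteristics, and both waves are smooth off these curves. So $w$ is $C^\infty$ there. The description of the starting points follows from the definition of regularity and from (10).

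**(B)** Fix $T$. Let $\mathcal G_n\subset\mathcal G$ consist of the data whose arcs up to time $T$ are covered by $n$ graphs of 2-Lipschitz functions $[0,T]\to[-2T,2T]$. By Baire's theorem, $\bigcup_n\operatorname{int}\overline{\mathcal G_n}$ is open and dense in $\mathcal U$.

Let $w_0^j\in\mathcal G_n$ converge to $w_0$. After passing to a subsequence, the $n$ graphs converge uniformly. Take a closed disc in $(0,T)\times\mathbb R$ disjoint from the limit graphs. For large $j$, the solution $w^j$ is locally Lipschitz in this disc.

The Riccati equation (2), read forward and backward in time, bounds $|y^j|$ and $|q^j|$ on the concentric disc of half the radius. The bound does not depend on $j$. By (S1), it passes to $w$. Hence $w$ is locally Lipschitz off the $n$ limit graphs. ∎
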